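\documentclass[11pt,reqno,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Gad}{\overline{\mathbf{G}}}
\newcommand{\Tad}{\overline{\mathbf{T}}}
\newcommand{\Kad}{\overline{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\lip}[1]{\|#1\|_{\mathrm{Lip}}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Cor}{Cor}

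\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Generation of homology by a single flat]{Generation of the homology of arithmetic locally symmetric spaces by the Hecke translates of a single flat}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the span of the compact maximal flats in the homology of a congruence locally symmetric space $M$ of rank $r$. The Hecke translates of any one such flat span the whole subspace of $H_r(M;\R)$ annihilated by the invariant forms. This holds for compact and noncompact $M$, except that for $\SL_n$ over a totally real field we add the classes of certain tori in the cusps. The main step is a non-vanishing theorem for periods over a fixed torus. It also shows that a Hilbert modular form has infinitely many non-vanishing central twists by ring class characters of any given totally real quadratic extension.
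\end{abstract}

\maketitle

\section{Introduction} \label{sec:introduction}

Let $M=\Gamma\backslash X$ be a manifold of finite volume, where $X$ is a symmetric space of noncompact type and rank $r$. When $M$ is closed and $r=1$, every essential loop can be pulled tight, and so closed geodesics generate $H_1(M)$. In higher rank, their place is taken by flat $r$-tori. For example, a basis of a totally real field $E$ of degree $r+1$ embeds the units of norm one of $E$ into $\SL_{r+1}(\Q)$. They act cocompactly on a maximal flat of $\SL_{r+1}(\R)/\SO(r+1)$, and this gives an $r$-cycle in every quotient by a congruence subgroup. Such tori are rigid arithmetic objects, and there is no process that deforms a given cycle into a sum of them. It is therefore not clear how much of $H_r(M)$ they see.

Compact maximal flats always exist \cite{PR}, and Pettet and Souto \cite{PS} showed that they cannot be homotoped into the ends of $M$. Souto asked whether they give interesting homology (see \cite{ANP}). Avramidi and Nguyen-Phan \cite{ANP} proved that they span subspaces of arbitrarily large dimension in finite coverings when $\Gamma\subset\SL_n(\Z)$. Tshishiku \cite{Tsh} did the same for certain orthogonal groups, and Zschumme \cite{Zsch} for all manifolds of finite volume covered by products of hyperbolic planes. These proofs follow Millson and Raghunathan \cite{MR}: they intersect the flats with totally geodesic cycles of complementary dimension, which exist only for special groups. Studenmund and Tshishiku \cite{ST} made the results quantitative. For Hilbert modular varieties, where $b_r(M)$ grows like $\vol(M)$, they obtained a span of dimension $\gg\vol(M)^{1/3}$ and asked whether this exponent is sharp.

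We determine the span exactly, at every level and for every group, up to an explicit contribution of the cusps that occurs for one family of groups. A single flat turns out to be enough.

Let $\G$ be a simply connected almost $\Q$-simple $\Q$-group of real rank $r\geq 1$, let $X$ be the symmetric space of $G=\G(\R)$, and let $\Gamma\subset\G(\Q)$ be a torsion-free congruence subgroup. A flat $F\subset X$ is \emph{$\Gamma$-compact} if its stabilizer in $\Gamma$ acts cocompactly on it. If $F$ is maximal, it then defines a class $[F]\in H_r(M;\R)$ up to a nonzero factor, and so does each \emph{Hecke translate} $\gamma F$ with $\gamma\in\G(\Q)$. By a \emph{cusp torus} we mean a cycle $(\Gamma\cap U)\backslash U\to M$, where $U$ is the unipotent radical of a rational parabolic subgroup and $\dim U=r$. Cusp tori exist only if $\G=\Res_{E_0/\Q}\SL_n$ with $E_0$ totally real (Lemma~\ref{lem:cusp-tori}).

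\begin{theorem} \label{thm:main}
Let $M=\Gamma\backslash X$ be as above and let $F\subset X$ be any $\Gamma$-compact maximal flat. Then the classes $[\gamma F]$ for $\gamma\in\G(\Q)$, together with the classes of the cusp tori if there are any, span exactly the subspace of $H_r(M;\R)$ that is annihilated by the $G$-invariant $r$-forms on $X$.
\end{theorem}

In the absence of cusp tori, the codimension of the span of the flats is thus bounded in terms of $X$ alone. For a Hilbert modular variety, it is at most a constant plus the number of cusps, so the correct exponent in the question of \cite{ST} is $1$. The theorem also shows that flats are homologically essential as soon as there is homology for them to represent:

\begin{corollary} \label{cor:every-flat}
Suppose that some class in $H^r(M;\R)$ vanishes on the cusp tori and is not represented by an invariant form. Then every compact maximal flat in every manifold commensurable with $M$ has a lift to a finite covering whose real homology class is nonzero.
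\end{corollary}

After passing to a suitable congruence covering, the hypothesis holds for all irreducible quotients of products of at least two hyperbolic planes, by arithmeticity and L\"uck's approximation theorem \cite{Lueck}. It also holds for the compact quotients of $\SU(p,q)$ in \cite[Chapter~VIII]{BW}. In the other direction, if $M$ is closed and $X$ is irreducible, then by \cite{VZ} the subspace in Theorem~\ref{thm:main} can be nonzero only if $X$ belongs to $\SL_n(\R)$, $\SL_n(\C)$, $\SO(p,q)$, $\SU(p,q)$ or $\Sp_{2n}(\R)$.

Theorem~\ref{thm:main} has content even for $r=1$. It implies that the closed geodesics attached to one real quadratic field span the rational homology of every compactified modular curve. Ash and Yasaki \cite{AY} proved this under the generalized Riemann hypothesis. Likewise, the tori attached to one totally real cubic field span $H_2(M;\Q)$ modulo the boundary for every torsion-free congruence subgroup of $\SL_3(\Z)$; compare the conjectures in \cite{AY3}.

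We deduce Theorem~\ref{thm:main} from a statement about periods. Call a function on $\Gamma\backslash G$ \emph{tame} if it lies in $L^\nu$ for some $\nu>1$ and if it and its gradient have moderate growth (see Section~\ref{sec:groups}).

\begin{theorem} \label{thm:periods}
Assume that $\G$ is not of type $G_2$, $F_4$ or $E_8$. Let $\T\subset\G$ be a $\Q$-anisotropic maximal $\Q$-torus and let $S=\T(\R)^0$. Let $f$ be a tame function on $\Gamma\backslash G$ whose integral over the compact orbit $\Gamma\gamma S$ vanishes for every $\gamma\in\G(\Q)$. Then for every bounded Lipschitz function $\psi$ of integral zero, we have
\[
\int_S\int_{\Gamma\backslash G}f(zs)\psi(z)\,dz\,ds=0 .
\]
\end{theorem}

\begin{corollary} \label{cor:L-values}
Let $E/E_0$ be a quadratic extension of totally real fields and let $\pi$ be the cuspidal representation of $\PGL_2(\A_{E_0})$ generated by a holomorphic Hilbert newform with all weights at least two. Then $L(\frac12,\pi_E\otimes\chi)\neq0$ for infinitely many characters $\chi$ of finite order of $\A_E^\times/E^\times\A_{E_0}^\times$.
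\end{corollary}

For CM extensions, results of this kind go back to Vatsal \cite{Vatsal}, who works in a tower of conductors $p^n$. In the real case the units are expected to keep the class numbers bounded in such a tower. Other approaches to non-vanishing over real quadratic fields are found in \cite{CN,VO}.

The proof of Theorem~\ref{thm:periods} starts from the equidistribution of Hecke translates, as in the work of Burger and Sarnak \cite{BS}. Along the translates of conductor $N$, this computes the correlation of $f$ and $\psi$ up to a distance of about $\log N$. The period, however, involves all distances up to the diameter of the orbit. We therefore choose $N$ such that the orbits have volume at most $N^\varepsilon$. Moduli of this kind come from Prachar's argument (see \cite{APR}) and were used for non-vanishing problems by Rohrlich \cite{Rohrlich}. The main new point is a power saving for each of the remaining correlations: if $N$ has only small prime factors, then two Hecke orbits of level $N$ that are traversed simultaneously are uncorrelated, unless they are related by a rational element of small height (Proposition~\ref{prop:rigidity}). This statement is modeled on Ratner's rigidity of joinings \cite{Ratner}, and it is akin to the mixing conjecture of Michel and Venkatesh \cite{MV,Khayutin}. Its proof uses the spectral gap and a recursion that resembles arguments in list decoding \cite{GKZ}. Theorem~\ref{thm:periods} itself is in the spirit of the theorem of A.~and S.~Katok \cite{KK} on periodic orbits of toral automorphisms.

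Sections~\ref{sec:groups} and~\ref{sec:hecke} set up the Hecke correspondences, and Section~\ref{sec:units} constructs the moduli $N$. Sections~\ref{sec:flats} and~\ref{sec:forms} provide the passage from periods to homology. The correlation estimate and the proofs of the results above are in Section~\ref{sec:periods}. We do not treat non-congruence subgroups, and we do not decide whether the cusp tori can be omitted from Theorem~\ref{thm:main}.

\section{Algebraic groups, adeles and the spectral gap} \label{sec:groups}

We realize the adjoint group $\Gad$ inside $\SL(\g)$ and fix a lattice $\g_\Z$ in the Lie algebra $\g$. An element $\rho$ of $\Gad$ acts on $\G$ by an automorphism $x\mapsto\rho(x)$. We write $|g|_v$ for the operator norm at a place $v$, and $\|g\|=\prod_v|g|_v$ for $g\in\Gad(\A)$. Norms of elements of $\G$, congruences between them, and their products with elements of $\Gad$ always refer to their images under $\Ad$.

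Let $\Kad_p\subset\Gad(\Q_p)$ be the group of elements of norm one. All our results may be proved after shrinking $\Gamma$. So we assume that $\Gamma$ is neat and equal to $\G(\Q)\cap K$, where $K=\prod_pK_p$ is compact open, $\Ad K_p\subset\Kad_p$, and $\Kad_p$ preserves $K_p$. For large $p$, we have $K_p=\G(\Z_p)=\Ad^{-1}(\Kad_p)$. We write $K(N)$ for the group of elements of $K$ that are congruent to $1$ modulo $N$.

Let $Y=\G(\Q)\backslash\G(\A)$. By strong approximation, $Y/K=\Gamma\backslash G$. The space $Y$ and all compact groups carry their invariant probability measures. The letters $C$ and $\delta$ denote large and small positive constants that may change from line to line. They and the implied constants depend only on $\G$, $K$ and the torus fixed in Section~\ref{sec:hecke}, unless we say otherwise.

Fix a left-invariant Riemannian metric $d$ on $G$. For a function $f$ on $Y$, let $\lip{f}$ be the sum of $\sup|f|$ and the Lipschitz constant of $f$ along the $G$-orbits. The \emph{height} $\hgt(z)$ of $z\in Y$ is the exponential of the distance from $zK$ to the base point of $\Gamma\backslash G$. Let $B\geq2$. By reduction theory, the set $\{\hgt>B\}$ has measure $\ll B^{-\delta}$. If $\hgt(z)\leq B$, then
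\begin{equation} \label{eq:injective}
(b,\kappa)\mapsto zb\kappa\quad\text{is injective on }\{b\in G:d(b,1)\leq B^{-C}\}\times K .
\end{equation}

A locally Lipschitz function $f$ on $Y/K$ is \emph{tame} if $f\in L^\nu$ for some $\nu>1$ and $|f|+|\nabla f|$ is bounded by a polynomial in $\hgt$. Its truncation is $f^B=\chi(\hgt/B)f$, where $0\leq\chi\leq 1$ is a fixed Lipschitz function that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. The functions $f^B$ are tame uniformly in $B$, and with constants depending on $f$ we have
\begin{equation} \label{eq:truncation}
\lip{f^B}\ll B^C,\qquad \|f-f^B\|_1\ll B^{-\delta}.
\end{equation}

Let $L^2_0(Y)$ be the space of square-integrable functions of integral zero, and let $e_p$ be the projection onto its $K_p$-invariant vectors. We use property $(\tau)$ in the following uniform form (see \cite{Clozel} and \cite[Section~4]{EMMV}; the passage from Sobolev to Lipschitz norms is by smoothing).

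\begin{theorem}[Spectral gap] \label{thm:gap}
For all primes $p$ and all $g\in\G(\Q_p)$, the operator $e_pge_p$ on $L^2_0(Y)$ has norm $\ll|g|_p^{-\delta}$. For $g\in G$ and $f,\psi\in L^2_0(Y)$, we have $|\langle gf,\psi\rangle|\ll|g|_\infty^{-\delta}\lip{f}\lip{\psi}$.
\end{theorem}

For $\theta\in\Gad(\Q_p)$, let $e_p^\theta$ be the projection onto the $\theta(K_p)$-invariant vectors. By the Cartan decomposition, the group $\theta(K_p)$ meets $\gg|\theta|_p^\delta$ cosets of $K_p$, whereas only $\ll t^C$ cosets have norm at most $t$. Taking for $t$ a small power of $|\theta|_p$, we get
\begin{equation} \label{eq:angle}
\|e_pe_p^\theta\|^2=\|e_pe_p^\theta e_p\|\leq\int_{\theta(K_p)}\|e_pke_p\|\,dk\ll|\theta|_p^{-\delta}.
\end{equation}
Operators at different primes commute, so these bounds can be multiplied. Here and below, a product of one implied constant for each prime is absorbed by decreasing $\delta$.

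\begin{lemma} \label{lem:mixing}
Let $\theta\in\Gad(\A_f)$ and $g\in G$. Let $\psi$ be a $\theta(K)$-invariant function on $Y$ with $\lip\psi\leq1$ and $\int\psi=0$. If $f$ is $K$-invariant and $\lip f\leq1$, then
\[
\int_Yf(z)\psi(zg)\,dz\ll(|g|_\infty\|\theta\|)^{-\delta}.
\]
For a tame function $f$ and all its truncations, the same holds with constants depending on $f$.
\end{lemma}

\begin{proof}
The integral is $\ll\|\theta\|^{-\delta}$ by \eqref{eq:angle} and $\ll|g|_\infty^{-\delta}$ by Theorem~\ref{thm:gap}. Take the geometric mean. In the tame case, apply \eqref{eq:truncation} with $B$ a small power of $|g|_\infty\|\theta\|$.
\end{proof}

\section{Tori and Hecke correspondences} \label{sec:hecke}

In this section and the next, $\G$, $\T$ and $S$ are as in Theorem~\ref{thm:periods}. Let $\Tad$ be the image of $\T$ in $\Gad$. By the assumption on the type, $\Tad$ has a cocharacter over $\overline\Q$ that is nontrivial on every simple factor and has weights $-1,0,1$ on $\g$. We call such cocharacters \emph{minuscule}.

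\begin{lemma} \label{lem:good-primes}
There is a finite Galois extension $L/\Q$ that splits $\T$ and has the following property. For every large prime $p$ that splits completely in $L$, there is an element $a_p\in\Tad(\Q)$ that lies in $\Ad S$, in $\Kad_\ell$ for all $\ell\neq p$, and in $\mu_p(p)\Kad_p$ for a minuscule cocharacter $\mu_p$ of $\Tad$ over $\Q_p$.
\end{lemma}

\begin{proof}
Let $L_0$ be a Galois splitting field of $\T$ and let $\mu$ be minuscule. Consider the $\Q$-homomorphism $\Res_{L_0/\Q}\mathbb{G}_m\to\Tad$ given by $x\mapsto\prod_{\sigma\in\Gal(L_0/\Q)}\sigma(\mu(x))$. It maps the $\ell$-adic units into $\Kad_\ell$ for almost all $\ell$. At the remaining primes it does so for the units that are congruent to $1$ modulo a suitable ideal $\mathfrak m$. Let $L$ contain the narrow ray class field of $L_0$ modulo $\mathfrak m$. Then a prime of $L_0$ above $p$ has a totally positive generator $x\equiv1\bmod\mathfrak m$, and we let $a_p$ be the image of $x$.
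\end{proof}

We call these primes \emph{good}, and we are free to discard finitely many of them. For a finite set $P$ of good primes, let $N_P$, $K_P$ and $a_P$ be the products of the $p$, $K_p$ and $a_p$ over $p\in P$. Choose $s_p\in S$ with $\Ad s_p=a_p$, let $s_P=\prod s_p$, and set
\[
z\cdot a_P:=a_P^{-1}(z)\,s_P^{-1}\qquad(z\in Y).
\]
This map preserves the measure and commutes with $G$, and we have $(zk)\cdot a_P=(z\cdot a_P)\,a_P^{-1}(k)$ for $k\in\G(\A_f)$. For a function $f$ on $Y$, we put $f_P(z)=f(z\cdot a_P)$. If $f$ is $K$-invariant, then $f_P$ is $a_P(K)$-invariant, and the average of $f_P(zk)$ over $k\in K_P$ is a Hecke operator applied to $f$. For $P=I\sqcup J$, $k\in K_J$ and $k'\in K_I$, we have
\begin{equation} \label{eq:composition}
f_P(zkk')=f_I\bigl(((zk)\cdot a_J)\,a_J^{-1}(k')\bigr),
\end{equation}
and $a_J^{-1}$ is an automorphism of $K_I$.

\begin{lemma} \label{lem:fixed-points}
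Let $p$ be good, let $g\in\Gad(\Q_p)$, and let $0<\delta\leq1$. If $g$ is integral and $g\equiv1\bmod p$, then $a_p^{-1}ga_p\in\Kad_p$. Otherwise,
\[
\int_{K_p}|a_p^{-1}k^{-1}gka_p|_p^{-\delta}\,dk\ll(p|g|_p)^{-\delta/4}.
\]
\end{lemma}

\begin{proof}
Let $\g_{\Z_p}=\g_{-1}\oplus\g_0\oplus\g_1$ be the grading by $\mu_p$. The first claim follows from the factorization of the first congruence subgroup of $\Kad_p$ into root groups and a torus, because $\mu_p(p)$ scales each root group by $1$ or $p^{\pm1}$.

The norm in the integral is at least $|g|_p/p^2$, which settles the case $|g|_p\geq p^3$. In the remaining case, it is enough to show that the norm equals $1$ only on a set of measure $O(1/p)$. If it equals $1$, then $k^{-1}gk$ preserves $\g_{-1}\oplus p\g_0\oplus p^2\g_1$, and so $gk\g_{-1}\subset k\g_{-1}+p\g_{\Z_p}$. If $|g|_p=p^t>1$, this says that the nonzero reduction of $p^tg$ kills $k\g_{-1}$ modulo $p$. If $g$ is integral, it says that the nontrivial reduction of $g$ stabilizes $k\g_{-1}$. Over $\overline{\mathbb F}_p$, the translates of $\g_{-1}$ span $\g$, and the stabilizer of $\g_{-1}$ is a parabolic subgroup that contains no nontrivial normal subgroup of $\Gad$. So in both cases $k$ reduces into a proper subvariety of $\G_{\mathbb F_p}$ of bounded degree, and the Lang--Weil bound applies.
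\end{proof}

In particular, $K(N_P)\subset a_P(K)$. The next lemma is the usual pointwise equidistribution of Hecke points (compare \cite{COU}).

\begin{lemma} \label{lem:equidistribution}
Let $I$ be a finite set of good primes. Let $\Phi$ be a function on $Y$ that is invariant under $a_p(K_p)$ for $p\in I$ and under an open subgroup of index $Q$ in $\prod_{p\notin I}K_p$. Then for all $z\in Y$,
\[
\int_{K_I}\Phi(zk)\,dk=\int_Y\Phi+O\bigl((Q\hgt(z))^C\lip\Phi\,N_I^{-\delta}\bigr).
\]
\end{lemma}

\begin{proof}
Let $\lip\Phi=1$ and let $\Phi_1(z)$ be the difference of the two integrals. By \eqref{eq:angle}, we have $\|\Phi_1\|_2\ll N_I^{-\delta}$. The function $\Phi_1$ is $1$-Lipschitz and invariant under a subgroup of index $Q$ in $K$. If $|\Phi_1(z)|=t$, then by \eqref{eq:injective} we have $|\Phi_1|\geq t/2$ on a set of measure $\gg Q^{-1}\hgt(z)^{-C}t^{\dim G}$. Comparing the two estimates gives the bound for $t$.
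\end{proof}

For $K$-invariant functions $f$ and $\psi$, we define the \emph{correlation}
\[
\Cor_P(z,z'):=\int_{K_P}f_P(zk)\,\psi_P(z'k)\,dk\qquad(z,z'\in Y).
\]
For $g\in\Gad(\A)$, let $D_P(g)$ be the product of the primes $p\in P$ at which $g$ is not integral or not congruent to $1$. The \emph{weight} of $g$ is $w_P(g)=\|g\|D_P(g)$.

\begin{lemma} \label{lem:related}
Let $\lip f,\lip\psi\leq1$ and $\int\psi=0$. Let $z'=\rho(z)u$ with $\rho\in\Gad(\Q)$ and $u\in\G(\A)$, and put $w=w_P(u^{-1}\rho)$. Then
\[
\Cor_P(z,z')\ll w^{-\delta}+(w\hgt(z))^CN_P^{-\delta}.
\]
For the truncation $f^B$ of a tame function $f$, the same holds with an additional factor $B^C$ in the second term and with constants depending on $f$.
\end{lemma}

\begin{proof}
Let $g=u^{-1}\rho$, let $J$ be the set of primes dividing $D_P(g)$, and let $I=P\setminus J$. For $k=k_Jk_I\in K_P$, we have $z'k=\rho(zk)\,u\,g(k)^{-1}k$. The element $g(k_I)^{-1}k_I$ is congruent to $1$ modulo $N_I$, so it leaves $\psi_P$ invariant. Hence
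\[
\psi_P(z'k)=\Psi(zk),\quad\text{where}\quad\Psi(y):=\psi_P\bigl(\rho(y)\,u\,g(k_J)^{-1}k_J\bigr).
\]
Fix $k_J$ and put $\theta=k_J^{-1}gk_J$. Replacing $y$ by $yv$ multiplies the argument of $\psi_P$ on the right by $\theta(v)$. So $\Psi$ has integral zero, is invariant under $\theta^{-1}a_P(K)$, and satisfies $\lip\Psi\ll w$. By Lemma~\ref{lem:fixed-points}, it is invariant under $a_p(K_p)$ for $p\in I$. Lemma~\ref{lem:equidistribution} thus applies to $f_P\Psi$ at the point $zk_J$, with $Q\ll w^C$ and $N_I\geq N_P/w$. It replaces the average over $k_I$ by $\int_Yf_P\Psi$, at the cost of the second term.

Since $\Ad G$ has finite index in $\Gad(\R)$, the function $\Psi$ is the translate of a function of bounded Lipschitz norm by an element of $G$ of norm $\asymp|g|_\infty$. After the change of variables $y\mapsto y\cdot a_P$, Lemma~\ref{lem:mixing} gives
\[
\int_Yf_P\Psi\ll|g|_\infty^{-\delta}\prod_p|a_P^{-1}\theta a_P|_p^{-\delta}.
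\]
By Lemma~\ref{lem:fixed-points}, the average of the right side over $k_J$ is $\ll w^{-\delta}$.
\end{proof}

\section{Unit groups and congruence subgroups} \label{sec:units}

The group $\Lambda=\Gamma\cap S$ is free abelian and cocompact in $S$. For a squarefree product $N$ of good primes, let $\Lambda(N)=\Lambda\cap K(N)$. We need moduli for which $\Lambda/\Lambda(N)$ is small and for which there are few accidental congruences between $\Lambda$ and $\Gad(\Q)$. For $\lambda\in\Lambda/\Lambda(N_P)$ and $\rho\in\Gad(\Q)$, put
\[
W(\lambda,\rho):=\|\rho\|\,D_P(\lambda^{-1}\rho).
\]

\begin{proposition} \label{prop:moduli}
Let $\delta,\varepsilon,\eta>0$. There are finite sets $P$ of good primes, with $N=N_P$ arbitrarily large, such that the following conditions hold:
\begin{enumerate}
\item The index $[\Lambda:\Lambda(N)]$ and all primes in $P$ are at most $N^\varepsilon$.
\item We have $\sum W(\lambda,\rho)^{-\delta}\leq\eta$, where the sum runs over all pairs with $\rho\notin\Ad(\lambda\Lambda(N))$ and $W(\lambda,\rho)\leq N^{1/30}$.
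\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $\varepsilon\leq\delta/240$. Call $N$ \emph{regular} if $[\Lambda(N/D):\Lambda(N)]\leq D^\varepsilon$ for all $D\mid N$. A product of coprime regular numbers $N_j$ is regular, because $\Lambda(N/D)/\Lambda(N)$ embeds into the product of the corresponding groups for the $N_j$. Fix an integer $m\geq(4+6\operatorname{rank}\Lambda)/\varepsilon$. By a \emph{Chebotarev set} we mean a set of good primes that contains all large primes with a given Frobenius class in some finite Galois extension of $\Q$.

\textbf{Step 1:} Let $\mathcal P$ be a Chebotarev set. We show that for all large $Z$, there is a regular product $N$ of primes in $\mathcal P\cap[Z,Z^2]$ with $Z^{m/2}\leq N\leq Z^{2m}$.

Let $d$ run over the products of two distinct primes up to $\log Z$ that are unramified in the field defining $\mathcal P$. There are $\gg(\log Z/\log\log Z)^2$ such $d$. By the Siegel--Walfisz theorem with a Chebotarev condition, which is contained in \cite{MM}, there are for each $d$ at least $\gg Z/\log Z$ integers $k\in[Z,2Z]$ with $kd+1\in\mathcal P$. So for large $Z$, one value of $k$ works for $m$ different $d$. Let $N$ be the product of these $m$ primes. The least common multiple of the numbers $p-1$ with $p\mid N$ is at most $k\prod_{\ell\leq\log Z}\ell\leq Z^3$. As $\T$ splits at good primes, we get $[\Lambda:\Lambda(N)]\leq Z^{3\operatorname{rank}\Lambda}\leq Z^{\varepsilon m/2}$.

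As long as some divisor $D$ violates regularity, replace $N$ by $N/D$. Each such step divides the index by more than $D^\varepsilon$. So the product of the removed divisors is at most $Z^{m/2}$, and the claim follows.

\textbf{Step 2:} Let $\rho\in\Gad(\Q)\setminus\Ad\Lambda$. We find finitely many Chebotarev sets such that for each $\lambda\in\Lambda$, one of them consists of primes $p$ with $\lambda^{-1}\rho\not\equiv1\bmod p$. This is Chevalley's argument \cite{Chevalley}.

If $\rho\notin\Tad(\Q)$, then $\rho$ does not reduce into $\Tad$ modulo large primes, and one set is enough. Let $\rho\in\Tad(\Q)$. The group $\Tad(L)\cong(L^\times)^{\dim\T}$ is the product of a finite group and a free abelian group. Hence its quotient by $\Ad\Lambda$ is residually finite, and there is an $n$ such that $\rho\Ad\Lambda$ contains no $n$th power of an element of $\Tad(L)$. Let $\sigma$ represent one of the finitely many classes in $\rho\Ad\Lambda$ modulo $(\Ad\Lambda)^{2n}$. Choose a character of $\Tad$ whose value $x$ at $\sigma$ is not an $n$th power in $L$. By the Grunwald--Wang theorem \cite[Chapters~IX and~X]{AT}, an element of $L$ that is a $2n$th power in almost all completions is an $n$th power in $L$. So, if $L'/\Q$ is a Galois extension containing $L$ and all $2n$th roots of $x$, then some element of $\Gal(L'/L)$ fixes none of these roots. The large primes $p$ whose Frobenius class contains this element form a Chebotarev set. For such $p$, the number $x$ is not a $2n$th power modulo some prime of $L$ above $p$. As the roots generate the character group of $\Tad$, no element of $\sigma(\Ad\Lambda)^{2n}$ is congruent to $1$ modulo $p$.

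\textbf{Step 3:} Fix a large $Z$. For $j\geq0$, let $N_j$ be given by Step~1 at the scale $Z^{3^j}$. We choose the Chebotarev sets in such a way that each of the countably many sets from Step~2 is used for infinitely many $j$. This is possible because we can use the set of all good primes until the scale is large enough for the next prescribed set. The $N_j$ are coprime and satisfy $N_{j+1}\leq N_j^{12}$. Let $N=N_0\cdots N_i$ with $i\to\infty$. Then $N$ is regular, $N\leq N_i^6$, and the first condition holds.

For given $\rho$ and $D$, at most $D^\varepsilon$ classes $\lambda$ have $D_P(\lambda^{-1}\rho)=D$. Therefore
\begin{equation} \label{eq:defect-sum}
\sum_{\lambda:\,D_P(\lambda^{-1}\rho)>1}D_P(\lambda^{-1}\rho)^{-\delta/2}\leq\prod_{p\in P}(1+p^{-\delta/4})-1,
\end{equation}
and the right side tends to zero as $Z\to\infty$, uniformly in $i$. In the pairs with $\rho\in\Ad\Lambda$ that occur in the second condition, we have $D_P(\lambda^{-1}\rho)>1$. Since $\sum_{\rho\in\Ad\Lambda}\|\rho\|^{-\delta}$ converges, we can fix $Z$ such that these pairs contribute at most $\eta/2$ and \eqref{eq:defect-sum} is at most $1$.

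An element $\rho\notin\Ad\Lambda$ then contributes at most $2W(\rho)^{-\delta/2}$, where $W(\rho)=\min_\lambda W(\lambda,\rho)$. We count the $\rho$ with $W(\rho)\leq t$, where $t$ is large and $t\leq N^{1/30}$. Take the least $j$ with $N_j\geq t^5$. Then $j\leq i$ and $N_j\leq t^{60}$. Suppose that $W(\lambda,\rho)\leq t$ and $W(\lambda',\rho')\leq t$ with $\lambda\equiv\lambda'\bmod N_j$. After clearing denominators, $\rho-\rho'$ is an integral matrix with entries $\ll t^2$ that is divisible by an integer $\geq N_j/t^2$. So $\rho=\rho'$. Hence there are at most $[\Lambda:\Lambda(N_j)]\leq t^{60\varepsilon}\leq t^{\delta/4}$ such $\rho$.

Finally, only finitely many $\rho$ have bounded norm, and by Step~2 we have $W(\rho)\to\infty$ as $i\to\infty$ for each $\rho\notin\Ad\Lambda$. So the minimum of $W(\rho)$ over these $\rho$ tends to infinity. Together with the count above, this shows that their total contribution tends to zero.
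\end{proof}

\section{Flats and the Tits building} \label{sec:flats}

We first attach a torus to a compact flat. Let $F\subset X$ be a $\Gamma$-compact maximal flat. Write $F=A\cdot o$, where $A$ is the identity component of a maximal $\R$-split torus and $o\in F$.

\begin{lemma} \label{lem:torus}
There is a $\Q$-anisotropic maximal $\Q$-torus $\T\subset\G$ such that $\T(\R)^0$ is the product of $A$ and a compact group that fixes $F$ pointwise.
\end{lemma}

\begin{proof}
By Bieberbach's theorem, a subgroup $\Z^r\subset\Gamma$ acts on $F$ by a lattice of translations. It lies in the centralizer of $A$, which is the product of $A$ and a compact group fixing $F$ pointwise. The identity component of its Zariski closure is therefore a $\Q$-torus $\T_0$. This torus contains the hyperbolic parts of its elements, hence it contains $A$. It is anisotropic because its arithmetic subgroups are Zariski dense. Let $\T\supset\T_0$ be a maximal $\Q$-torus. Its $\Q$-split part lies in the Zariski closure of $A$, hence in $\T_0$, and so it is trivial.
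\end{proof}

On a hyperbolic space, a rapidly decaying closed $1$-form with vanishing integrals over all geodesics has a canonical primitive, namely the one that vanishes at infinity. We need the analog in higher rank. The idea of averaging the Solomon--Tits contraction over the chambers also appears in bounded cohomology \cite{Monod}.

\begin{proposition} \label{prop:primitive}
Let $\mathcal Z$ be the space of closed $r$-forms $\omega$ on $X$ such that $\omega$ and each of its covariant derivatives decay exponentially and such that $\omega$ has integral zero over every maximal flat. There is a $G$-equivariant linear map $\mathsf Q\colon\mathcal Z\to\Omega^{r-1}(X)$ with $d\mathsf Q\omega=\omega$. For every $\delta>0$, it satisfies
\[
|\mathsf Q\omega(o)|\ll_\delta\max_{j\leq r}\sup_{x\in X}e^{\delta d(x,o)}|\nabla^j\omega(x)|.
\]
\end{proposition}

\begin{proof}
Let $\Delta$ be the Tits building of $X$. It is a simplicial complex of dimension $r-1$, and we order the vertices of each simplex by their types. We use the augmented chain complex of $\Delta$ and denote its boundary and coboundary by $\partial$ and $\partial^*$. Our cochains take values in differential forms on $X$. They are Borel functions of the simplex and are bounded in $C^\infty$ on compact subsets of $X$.

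\textbf{Step 1:} We integrate $\omega$ over cones. For a $j$-simplex $\sigma$ and $x\in X$, let $v_0,\ldots,v_j$ be the unit vectors at $x$ that point to its vertices. Define $c_\sigma\colon X\times[0,\infty)^{j+1}\to X$ by $c_\sigma(x,t)=\exp_x(\sum t_iv_i)$. Let $\beta_j(\sigma)\in\Omega^{r-1-j}(X)$ be the integral of $c_\sigma^*\omega$ over $t$, and put $\beta_{-1}=\omega$. If we identify $X$ with the Iwasawa group of a chamber containing $\sigma$, then $c_\sigma(\cdot,t)$ is a right translation that does not expand left-invariant vector fields. So the integral and its derivatives converge locally uniformly, and uniformly in $\sigma$. After adjusting the signs of the $\beta_j$, Stokes' theorem gives
\[
d\beta_j=\partial^*\beta_{j-1}\qquad(0\leq j\leq r-1).
\]
In particular, the value of $\beta_{r-1}$ on the fundamental cycle of an apartment is a constant function. At a point of the corresponding flat, it is the integral of $\pm\omega$ over that flat. Hence $\beta_{r-1}$ vanishes on all apartment cycles.

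\textbf{Step 2:} We construct a contraction. Fix an apartment and a chamber $b_0$ in it. If $\sigma$ is a simplex of this apartment that is not a chamber, then the convex hull of $b_0$ and $\sigma$ lies in a half-apartment and is contractible. By induction on the dimension, we choose a chain $h_{b_0}\sigma$ in this hull with $\partial h_{b_0}\sigma=\sigma-h_{b_0}\partial\sigma$. Every pair $(b,\sigma)$ of a chamber and a simplex of $\Delta$ is a $G$-translate of a unique pair $(b_0,\sigma_0)$ in the fixed apartment, and the stabilizer of the pair fixes its convex hull. So we obtain maps $h_b$ for all chambers $b$, equivariant under $G$, with $\partial h_b+h_b\partial=\mathrm{id}$ in degrees less than $r-1$. For a chamber $\sigma$, the cycle $\sigma-h_b\partial\sigma$ lies in an apartment.

Let $m_x$ be the probability measure on the set of chambers that is invariant under the stabilizer of $x\in X$. Its density with respect to $m_o$ is smooth in $x$. For a cochain $\gamma$, put
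\[
(\mathsf h\gamma)(\sigma)(x):=\int\gamma(h_b\sigma)(x)\,dm_x(b).
\]
Then $\partial^*\mathsf h\gamma=\gamma$ if $\gamma$ is a cocycle of degree $0\leq j<r-1$, and also if $\gamma$ has degree $r-1$ and vanishes on all apartment cycles.

\textbf{Step 3:} Put $\gamma_{r-1}=\beta_{r-1}$ and $\gamma_{j-1}=\beta_{j-1}-d\mathsf h\gamma_j$ for $j=r-1,\ldots,0$. Then $d\gamma_j=d\beta_j$. By downward induction, we have $\partial^*\mathsf h\gamma_j=\gamma_j$ and hence $\partial^*\gamma_{j-1}=d\beta_j-d\gamma_j=0$. As $\partial^*$ is injective in degree $-1$, we get $\gamma_{-1}=0$, that is, $\omega=d\mathsf h\gamma_0$. We set $\mathsf Q\omega=\mathsf h\gamma_0$. Every step is linear and equivariant, and at most $r$ derivatives were taken.
\end{proof}

\section{Cusp tori and tame forms} \label{sec:forms}

We now show that the cusp tori are the only obstruction to representing a class of degree $r$ by a form to which Theorem~\ref{thm:periods} applies.

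\begin{lemma} \label{lem:cusp-tori}
The unipotent radical $U$ of a proper rational parabolic subgroup of $\G$ has dimension at least $r$. If equality holds, then $\G=\Res_{E_0/\Q}\SL_n$ with $E_0$ totally real, and the parabolic subgroup is the stabilizer of a line or of a hyperplane.
\end{lemma}

\begin{proof}
Write $\G=\Res_{E_0/\Q}\G_0$ with $\G_0$ absolutely almost simple of absolute rank $\ell$. A flag variety of $\G_0$ of positive dimension has dimension at least $\ell$, with equality only for the two projective spaces in type $A_\ell$. So $\dim U\geq\ell[E_0:\Q]\geq r$. In the case of equality, $E_0$ is totally real, and $\G_0$ has a rational parabolic subgroup belonging to an end node of $A_\ell$. This forces $\G_0$ to be split.
\end{proof}

A form $\omega$ on $M$ has \emph{components} $g\mapsto(g^*\omega)_o(v)$ with $v\in\bigwedge T_oX$, which are functions on $\Gamma\backslash G$. We call $\omega$ \emph{tame} if it is smooth and all left-invariant derivatives of its components are tame.

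\begin{proposition} \label{prop:tame}
Every class in $H^r(M;\R)$ that vanishes on all cusp tori is represented by a tame closed form.
\end{proposition}

\begin{proof}
We may assume that $M$ is noncompact. Let $n=\dim M$ and let $\widehat M$ be the reductive Borel--Serre compactification. Zucker \cite{Zucker} proved that for large finite $q$, the $L^q$-cohomology of $M$ is canonically isomorphic to $H^*(\widehat M)$. The isomorphism is induced by a resolution of the constant sheaf, so it is compatible with the maps from $H_c^*(M)$. Consider the exact sequence
\[
H^{n-r-1}(\widehat M\setminus M)\to H_c^{n-r}(M)\to H^{n-r}(\widehat M).
\]
The boundary stratum of a parabolic subgroup with unipotent radical $U$ has dimension at most $n-\dim U-1\leq n-r-1$. So the group on the left is generated by the classes of points in strata of dimension $n-r-1$. The link of such a stratum is a cusp torus, and the class of the point maps to the Poincar\'e dual of that torus.

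By Poincar\'e duality, our class is a linear form on $H_c^{n-r}(M)$, and by the above it comes from a linear form on the $L^q$-cohomology. The latter is finite-dimensional, so the exact forms are closed in the Banach space of closed $L^q$-forms. Hence we get a continuous linear form on this space. By the Hahn--Banach theorem, it is given by integration against an $r$-form $\omega$ in $L^\nu$, where $\nu=q/(q-1)$. Then $\omega$ is closed as a current and represents our class.

Finally, we apply $\phi(\sqrt\square)$, where $\square$ is the Hodge Laplacian and $\phi$ is an even function with $\phi(0)=1$ and $\widehat\phi\in C_c^\infty(\R)$. This operator commutes with $d$, is chain homotopic to the identity, and has a smooth $G$-invariant kernel supported at bounded distance from the diagonal of $X$. All derivatives of the resulting form are thus in $L^\nu$, and they grow polynomially in the height by \eqref{eq:injective}.
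\end{proof}

\section{Periods along the Hecke translates of a torus} \label{sec:periods}

This section has four parts:
\begin{itemize}
\item In Section~\ref{subsec:list}, we show that few residue classes can have a large correlation with a given point.
\item In Section~\ref{subsec:rational}, we deduce that a large correlation always comes from a rational element of small weight.
\item In Section~\ref{subsec:summing}, we sum the correlations over the units and obtain Theorem~\ref{thm:periods}.
\item In Section~\ref{subsec:finishing}, we return to homology.
\end{itemize}

Until Section~\ref{subsec:finishing}, we keep the assumptions of Section~\ref{sec:hecke}. We fix a $K$-invariant function $\psi$ with $\lip\psi\leq1$ and $\int\psi=0$, and a relatively compact fundamental domain $\mathcal D$ for $\Lambda$ in $S$. We write $N=N_P$.

For $B\geq2$, let $\varrho\leq1/B$ be one tenth of the radius in \eqref{eq:injective}. Choose a set $\mathcal N\subset\{\hgt\leq B\}$ with $|\mathcal N|\leq B^C$ such that every $y\in Y$ of height at most $B$ can be written as
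\begin{equation} \label{eq:net}
y=zb\kappa\quad\text{with}\quad z\in\mathcal N,\ b\in G,\ d(b,1)\leq\varrho,\ \kappa\in K.
\end{equation}
We fix such decompositions, equivariantly under $K$. If $\kappa_I$ is the component of $\kappa$ in $K_I$, then
\begin{equation} \label{eq:rounding}
\psi_I(yk)=\psi_I(z\kappa_Ik)+O(1/B)\qquad(k\in K_I).
\end{equation}
Moreover, if $\hgt(y)\leq B$ and $B$ is at most a small fixed power of $N_J$, then Lemma~\ref{lem:equidistribution} applied to $(1-\chi(2\hgt/B))_J$ gives
\begin{equation} \label{eq:high}
\vol\{k\in K_J:\hgt((yk)\cdot a_J)>B\}\ll B^{-\delta}.
\end{equation}

\subsection{Bounding the number of large correlations} \label{subsec:list}

We cannot yet estimate the correlation of two given points. But among many points, large subsets must be related at some intermediate level, and there Lemma~\ref{lem:related} applies.

\begin{proposition} \label{prop:list}
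There is a constant $\delta>0$ such that for every $\xi>0$, there is some $c>0$ with the following property. Suppose that $B$ and all primes in $P$ are at most $N^c$. Let $\hgt(z)\leq B$, let $\mathcal H\subset K_P$ be a set of pairwise incongruent elements modulo $N$, and let $t_h\in\C$ with $|t_h|\leq1$. Then
\[
\int_{K_P}\Bigl|\sum_{h\in\mathcal H}t_h\psi_P(zhk)\Bigr|\,dk\ll_\xi B^{-\delta}|\mathcal H|+N^\xi .
\]
\end{proposition}

\begin{proof}
Fix a constant $\sigma>0$, independent of $\xi$, so small that the second term in Lemma~\ref{lem:related} saves a fixed power of $N_P$ whenever $w\hgt(z)\ll N_P^{4\sigma}$. Choose sets $P=P_0\supset P_1\supset\ldots\supset P_n$ with
\[
N_{P_i}^{\sigma/2}\leq N_{P_i}/N_{P_{i+1}}\leq N_{P_i}^\sigma,
\]
stopping as soon as $N_{P_n}^{(\dim\g)^2}\leq N^{\xi/2}$. For small $c$ this is possible, we have $n\ll_\xi1$, and $B$ is at most an arbitrarily small power of each $N_{P_i}/N_{P_{i+1}}$. We show by downward induction on $i$ that, with $P_i$ in place of $P$ and for all $z$, $\mathcal H$ and $t_h$, the integral is
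\begin{equation} \label{eq:induction}
\ll_\xi B^{-\delta}|\mathcal H|+B^{C(n-i)}N^{\xi/2}.
\end{equation}
The case $i=0$ proves the proposition. The case $i=n$ is trivial, since then $|\mathcal H|\leq N^{\xi/2}$. For the inductive step, write $P$ for $P_i$, let $I=P_{i+1}$, and let $J=P\setminus I$.

For $k\in K_J$ and $h\in\mathcal H$, consider the point $(zhk)\cdot a_J$. If its height is at most $B$, we decompose it as $z'b\kappa$ by \eqref{eq:net} and call $(z',\kappa\bmod N_I)$ the \emph{label} of $h$ at $k$. A \emph{cluster} is a set of exactly $s$ elements of $\mathcal H$ that have the same label at some $k$. Here $s$ is a large fixed power of $\lceil B\rceil$.

\textbf{Step 1:} We show that a cluster contributes $\ll B^{-\delta}s$ to the integral. Let $h$ and $h'$ have the same label at $k$. Then $(zh'k)\cdot a_J=((zhk)\cdot a_J)\,b\kappa$ with $d(b,1)\leq2\varrho$ and $\kappa\in K(N_I)$. Hence
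\[
zh'=zhu\quad\text{with}\quad u=b\,k\,a_J(\kappa)\,k^{-1},\qquad w:=w_P(u^{-1})\ll N_J^3 .
\]
By Lemma~\ref{lem:related} with $\rho=1$, the inner product of $\psi_P(zh\,\cdot)$ and $\psi_P(zh'\,\cdot)$ in $L^2(K_P)$ is $\ll B^{-\delta}$, unless $w\leq B$.

Fix $h$. If $w\leq B$, then the finite part of $u$ lies in one of at most $B^C$ cosets of $K(N_P)$. Indeed, there are at most $B^C$ choices for its coset modulo $K$, at most $B$ choices for $D_P(u^{-1})$, and then at most $B^C$ choices for the rest. If $h'$ and $h''$ lead to the same coset, then $zh''=zh'b'v$ with $d(b',1)\leq4\varrho$ and $v\in K(N_P)$. By \eqref{eq:injective}, we get $h''=h'v$, and so $h''=h'$. Thus the sum over the cluster has squared $L^2$-norm $\ll sB^C+s^2B^{-\delta}$. This proves the claim when $s\geq B^{C+1}$.

\textbf{Step 2:} We remove disjoint clusters from $\mathcal H$ until none is left. By Step~1, this costs $O(B^{-\delta}|\mathcal H|)$. By \eqref{eq:high}, the pairs $(h,k)$ without a label also contribute $O(B^{-\delta}|\mathcal H|)$.

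Now fix $k\in K_J$. Each label is taken by fewer than $s$ of the remaining elements. So the labeled ones can be divided into at most $s|\mathcal N|\leq B^C$ groups, in each of which the point $z'$ is constant and the classes $\kappa\bmod N_I$ are distinct. By \eqref{eq:composition} and \eqref{eq:rounding}, the integral over $K_I$ of the sum over one group is of the form covered by the induction hypothesis, up to an error of $O(1/B)$ for each element. Adding the bounds for the groups and integrating over $k$ gives \eqref{eq:induction}.
\end{proof}

\subsection{Recovering a rational element} \label{subsec:rational}

\begin{proposition} \label{prop:rigidity}
For every $\xi>0$, there is some $c>0$ with the following property. Suppose that $N$ is large and that all primes in $P$ are at most $N^c$. Let $f$ be $K$-invariant with $\lip f\leq1$, and let $x\in\mathcal D$ and $\tau\in K_P$. If $|\Cor_P(x,\tau)|>N^{-c}$, then there is some $\rho\in\Gad(\Q)$ with $\|\rho\|D_P(\tau^{-1}\rho)\leq N^\xi$.
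\end{proposition}

\begin{proof}
We choose $\xi_1$, $\xi_2$, $\xi_3$ and $c$ in this order, each sufficiently small in terms of $\xi$ and its predecessors. Split $P=I\sqcup J$ with $N^{\xi_1}\leq N_J\leq N^{2\xi_1}$, and let $B=N^{\xi_3}$.

\textbf{Step 1:} We find a large set of $k\in K_J$ on which the relative position of the two points is constant. By \eqref{eq:high}, outside a set of measure $O(B^{-\delta})$ we have decompositions
\[
(xk)\cdot a_J=zb\kappa,\qquad(\tau k)\cdot a_J=z'b'\kappa'
\]
as in \eqref{eq:net}. Put $h=\kappa'_I\kappa_I^{-1}$ and give $k$ the label $(z,z',h\bmod N_I)$. By \eqref{eq:composition} and \eqref{eq:rounding}, the average over $K_I$ of the integrand of $\Cor_P(x,\tau)$ is $\Cor_I(z,z'h)+O(1/B)$.

Apply Proposition~\ref{prop:list} to $I$ and $z'$ with the exponent $\xi_2$, and choose the $t_h$ to cancel the phases of the correlations. It shows that for a suitable constant $C_1$, the inequality $|\Cor_I(z,z'h)|\geq C_1B^{-\delta}$ holds for only $\ll B^\delta N^{\xi_2}$ classes $h$. So it holds for at most $N^{2\xi_2}$ labels. If each label were taken on a set of measure at most $N^{-3\xi_2}$, we would get $\Cor_P(x,\tau)\ll B^{-\delta}+N^{-\xi_2}$, contrary to the assumption. Hence the label is constant on a set $\mathcal E\subset K_J$ of measure greater than $N^{-3\xi_2}$.

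\textbf{Step 2:} We obtain congruences between rational elements. Fix $k_0\in\mathcal E$. For $k\in\mathcal E$, the equality of the labels gives identities
\[
xk=\alpha_k\,xk_0\,b\,a_J(\kappa),\qquad\tau k=\beta_k\,\tau k_0\,b'\,a_J(\kappa')
\]
in $\G(\A)$, where $\alpha_k,\beta_k\in\G(\Q)$, where $b,b'\in G$ are now within $2\varrho$ of the identity, and where $\kappa,\kappa'\in K$ satisfy $\kappa\equiv\kappa'\bmod N_I$. Comparing components shows that $\alpha_k$ and $\beta_k$ are integral outside $J$ and that
\begin{equation} \label{eq:conjugate}
\|\alpha_k\|,\|\beta_k\|\ll N_J^2,\qquad\beta_k\equiv\tau\alpha_k\tau^{-1}\bmod N_I .
\end{equation}

\textbf{Step 3:} Let $\mathcal A\subset\End(\g)$ be the $\Q$-span of $\Ad\G(\Q)$. We show that the $\Ad\alpha_k$ with $k\in\mathcal E$ span $\mathcal A$. Otherwise they are killed by a primitive linear form $\ell$ on the lattice $\mathcal A\cap\End(\g_\Z)$. Let $q$ be a prime with $N^{4\xi_2}\leq q\leq2N^{4\xi_2}$, so that $q\notin P$. As $\Gamma$ is Zariski dense and $q$ is large, the group $\Ad K_q$ spans this lattice modulo $q$. By the Lang--Weil bound, the set
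\[
V=\{\kappa\in K:\ell(\Ad a_J(\kappa_q)^{-1})\equiv0\bmod q\}
\]
has measure $O(1/q)$. Let $y_0=(xk_0)\cdot a_J$, and let $\phi\geq0$ be a fixed compactly supported Lipschitz function on $G$ that equals $1$ on the unit ball. Put
\[
\Phi(y)=\sup\{\phi(b):y\in y_0bV\},
\]
where the supremum of the empty set is zero. Then $\Phi$ is $K(q)$-invariant, $\lip\Phi\ll1$, and $\int\Phi\ll1/q$. By Step~2, we have $\Phi_J(xk)\geq1$ for $k\in\mathcal E$. So Lemma~\ref{lem:equidistribution} gives $\vol\mathcal E\ll1/q+q^CN_J^{-\delta}\ll N^{-4\xi_2}$, a contradiction.

\textbf{Step 4:} Choose a basis of $\mathcal A$ among the $\Ad\alpha_k$, and let $\Theta\in\End(\mathcal A)$ send each basis vector $\Ad\alpha_k$ to $\Ad\beta_k$. With respect to a fixed basis of the lattice, the entries of $\Theta$ have numerators and a common denominator of size $\ll N_J^C$. By \eqref{eq:conjugate}, the map $\Theta$ agrees modulo $p$ with conjugation by $\tau$ for every $p\in I$ at which our basis remains a basis. The product $N'$ of these primes is $\gg NN_J^{-C}$.

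The action by conjugation is a closed embedding $\Gad\hookrightarrow\SL(\mathcal A)\subset\End(\mathcal A)$. Its image is defined by fixed integral polynomials. Their values at $\Theta$ have numerators that are $\ll N_J^C$ and divisible by $N'$, so they vanish when $\xi_1$ is small. Thus $\Theta$ is conjugation by some $\rho\in\Gad(\Q)$. The entries of $\rho$ are fixed rational polynomials in those of $\Theta$. Hence $\|\rho\|\ll N_J^C$, and $\rho\equiv\tau$ modulo all primes dividing $N'$ outside a fixed finite set. This gives $\|\rho\|D_P(\tau^{-1}\rho)\ll N_J^C$, and the proposition follows.
\end{proof}

\subsection{Summing over the units} \label{subsec:summing}

\begin{proof}[Proof of Theorem~\ref{thm:periods}]
The double integral in the theorem converges absolutely in $s$ by Lemma~\ref{lem:mixing}. We denote it by $\mathcal I$. Constants may now depend on $f$.

Fix an exponent $\delta$ that is admissible for $f$ in Lemmas~\ref{lem:mixing}, \ref{lem:equidistribution} and~\ref{lem:related} and in \eqref{eq:high}. Let $\xi\leq1/30$ be small in terms of $\delta$ and the constants $C$ in these lemmas. Let $c\leq\xi$ be given by Proposition~\ref{prop:rigidity}. Let $B=N^{c_1}$ with $c_1\leq c$ so small that $\lip{f^B}\leq N^{c/2}$ for large $N$. Finally, let $\varepsilon$ be small in terms of $c_1$, $\delta$ and $\nu$, let $\eta>0$ be arbitrary, and let $P$ be given by Proposition~\ref{prop:moduli}. We put $R=[\Lambda:\Lambda(N)]\leq N^\varepsilon$ and let $N\to\infty$.

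\textbf{Step 1:} We use the vanishing of the periods. For $\lambda\in\Lambda$, write $\lambda_P$ for its image in $K_P$ and $\lambda_\infty$ for its image in $S$. For $k\in K_P$, we have $f_P(\lambda_\infty sk)=f_P(s\lambda_P^{-1}k)$. So $s\mapsto f_P(sk)$ is $\Lambda(N)$-periodic. Since $(sk)\cdot a_P=ss_P^{-1}a_P^{-1}(k)$, strong approximation shows that these points describe an orbit $\Gamma\gamma S$ in $Y/K$. Hence
\[
\Pi(k):=\int_{S/\Lambda(N)}(f^B)_P(sk)\,ds=\sum_{\lambda\in\Lambda/\Lambda(N)}\int_{\mathcal D}(f^B)_P(s\lambda_P^{-1}k)\,ds
\]
vanishes unless this orbit meets $\{\hgt>B\}$. Elements of $\mathcal D$ change the height by a bounded factor, so by \eqref{eq:high} the exceptional $k$ have measure $\ll RB^{-\delta}$. By Lemma~\ref{lem:equidistribution}, the average of $|(f^B)_P(sk)|^\nu$ over $K_P$ is bounded. H\"older's inequality now gives $\int|\Pi|\ll R(RB^{-\delta})^{1-1/\nu}=o(1)$. We multiply $\Pi$ by $\psi_P$ and integrate. With correlations formed from $f^B$ and $\psi$, we obtain
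\begin{equation} \label{eq:vanishing}
\sum_{\lambda\in\Lambda/\Lambda(N)}\int_{\mathcal D}\Cor_P(s,\lambda_P)\,ds=o(1).
\end{equation}

\textbf{Step 2:} Consider the classes that contain an element $\lambda$ with $\|\lambda\|\leq N^\xi$. Such an element is unique in its class, because congruent integral matrices of this size are equal. By Lemma~\ref{lem:equidistribution},
\[
\Cor_P(s,\lambda_P)=\int_{K_P}(f^B)_P(k\lambda_\infty s)\psi_P(k)\,dk=\int_Yf^B(z\lambda_\infty s)\psi(z)\,dz+O(N^{-\delta/2}).
\]
By Lemma~\ref{lem:mixing} and dominated convergence, these classes contribute $\mathcal I+o(1)$ to \eqref{eq:vanishing}.

\textbf{Step 3:} Let $\lambda$ be any other class and let $s\in\mathcal D$. By Proposition~\ref{prop:rigidity}, either $|\Cor_P(s,\lambda_P)|\leq N^{-c/2}$, or there is some $\rho\in\Gad(\Q)$ with $W(\lambda,\rho)\leq N^\xi$. In the second case, $\rho\notin\Ad(\lambda\Lambda(N))$, because the class has no element of norm at most $N^\xi$. We apply Lemma~\ref{lem:related} with $z=s$ and $u=\rho(s)^{-1}\lambda_P$. The weight is $\asymp W(\lambda,\rho)$, and so
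\[
\Cor_P(s,\lambda_P)\ll W(\lambda,\rho)^{-\delta}+N^{-\delta/2}.
\]
By Proposition~\ref{prop:moduli}, these classes contribute $O(\eta)+o(1)$ to \eqref{eq:vanishing}. Hence $\mathcal I\ll\eta$, with an implied constant independent of $\eta$, and therefore $\mathcal I=0$.
\end{proof}

The proof used only the $S$-orbits through elements of $\G(\A_f)$ that are trivial outside the good primes. This gives the application to $L$-functions.

\begin{proof}[Proof of Corollary~\ref{cor:L-values}]
Embed $E$ into $M_2(E_0)$, let $\G=\Res_{E_0/\Q}\SL_2$, and let $\T$ be the torus of elements of norm one in $E$. Fix a finite place $v$ of $E_0$ and discard its residue characteristic from the good primes. As $\pi_v$ is infinite-dimensional, no open subgroup of $\mathcal O_{E_v}^\times$ acts trivially on it. So $\pi_v$ contains infinitely many characters $\chi_0$ of $\mathcal O_{E_v}^\times$. Fix one of them.

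Choose a pure tensor $\varphi\in\pi$ that transforms by $\chi_0$ at $v$. At each real place, we take a lowest weight vector for the rotation group of a point on the geodesic of $\T$. By weak approximation for the determinant, we can translate $\varphi$ at the finite places other than $v$ so that its restriction $f$ to $Y$ is nonzero. We shrink $K$ so that $f$ is $K$-invariant. The matrix coefficient $\langle sf,f\rangle$ of a holomorphic discrete series is then a positive multiple of a product of negative powers of hyperbolic cosines. So the conclusion of Theorem~\ref{thm:periods} fails for $\psi=\overline f$.

Hence there is some $g\in\G(\A_f)$, trivial at $v$, such that $s\mapsto\varphi(sg)$ has nonzero mean on $S$. The function $t\mapsto\varphi(tg)$ on the compact group $\A_E^\times/E^\times\A_{E_0}^\times$ therefore has a nonzero integral against a character $\chi$ that is trivial on $S$. Such a character has finite order, and its restriction to $\mathcal O_{E_v}^\times$ is $\chi_0^{-1}$. By Waldspurger's theorem \cite{Waldspurger}, the non-vanishing of this period implies $L(\frac12,\pi_E\otimes\chi)\neq0$. Different $\chi_0$ give different $\chi$.
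\end{proof}

\subsection{From periods to homology} \label{subsec:finishing}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
An invariant $r$-form vanishes on every maximal flat, because a reflection in the Weyl group reverses the orientation of the flat. It has integral zero over a cusp torus, because it is bounded and the torus can be homotoped to have arbitrarily small volume. By duality, it remains to show that a class in $H^r(M;\R)$ that vanishes on all $[\gamma F]$ and on all cusp tori is represented by an invariant form. This statement may be checked in a finite covering.

Assume first that $\G=\Res_{E_0/\Q}\G_0$ is of type $G_2$, $F_4$ or $E_8$. Then every class of degree $r$ is invariant. Indeed, the unipotent radical $U$ of a proper rational parabolic subgroup has dimension at least $5$, $15$ or $57$ times $[E_0:\Q]$, respectively, and so $r<\frac12\dim U$. In degrees below all the numbers $\frac12\dim U$, the cohomology is represented by square-integrable automorphic forms by a theorem of Grobner \cite{Grobner}; for compact $M$ this is Matsushima's formula. A nontrivial irreducible subrepresentation of $L^2(\Gamma\backslash G)$ is nontrivial on every noncompact simple factor, by strong approximation. For these types, a nontrivial irreducible unitary representation of a simple factor has no cohomology in degrees up to and including its real rank \cite[Section~8]{VZ}. The claim follows from the K\"unneth formula.

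For the other types, represent the class by a tame form $\omega$ as in Proposition~\ref{prop:tame}, and regard $\omega$ as a $\Gamma$-invariant form on $X$. After subtracting the invariant form $\int_{\Gamma\backslash G}g^*\omega\,dg$, we may assume that all components of $\omega$ have integral zero. We must show that $\omega$ is exact on $M$. For $\psi\in C_c^\infty(\Gamma\backslash G)$, consider the closed form
\[
\omega_\psi:=\int_{\Gamma\backslash G}\psi(g)\,g^*\omega\,dg
\]
on $X$. For $h\in G$, we have $h^*\omega_\psi=\omega_{\psi^h}$, where $\psi^h(g)=\psi(gh^{-1})$. The components of $\omega_\psi$ and of its derivatives at $h\cdot o$ are of the form $\int f(gh)\psi(g)\,dg$, where $f$ is tame and has integral zero. They do not change when we subtract a constant from $\psi$. So by Lemma~\ref{lem:mixing} they decay exponentially, with bounds proportional to $\lip\psi$.

Now let $f$ be the component of $\omega$ along the unit $r$-vector tangent to $F$ at $o$, and let $\T$ be the torus from Lemma~\ref{lem:torus}. Then $f$ is invariant under the compact part of $S$, and its integral over $\Gamma\gamma S$ is a multiple of the value of our class on $[\gamma F]$. So Theorem~\ref{thm:periods} applies and gives
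\[
\int_{hF}\omega_\psi=\int_A\int_{\Gamma\backslash G}f(ga)\psi^h(g)\,dg\,da=0\qquad(h\in G).
\]
Since $G$ is transitive on the maximal flats, $\omega_\psi$ lies in the space $\mathcal Z$ of Proposition~\ref{prop:primitive}.

By the estimate in that proposition, $\psi\mapsto\mathsf Q\omega_\psi(o)$ is a distribution on $\Gamma\backslash G$ with values in $\bigwedge^{r-1}T_o^*X$. It is equivariant under the stabilizer of $o$, so it is the family of components of a current $\beta$ of degree $r-1$ on $M$. Define $\beta_\psi$ in the same way as $\omega_\psi$. Then $\beta_\psi$ and $\mathsf Q\omega_\psi$ agree at $o$ for all $\psi$, and by equivariance they agree everywhere. Hence
\[
(d\beta)_\psi=d\beta_\psi=\omega_\psi\quad\text{for all }\psi,
\]
which means that $d\beta=\omega$. As currents compute the de Rham cohomology, the class of $\omega$ is zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:every-flat}]
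Compactness of a flat depends only on the commensurability class of the lattice, so the given flat lifts to a $\Gamma$-compact flat $F\subset X$. By Theorem~\ref{thm:main}, some class $[\gamma F]$ is nonzero in $\Gamma\backslash X$. Thus $[F]$ is nonzero in $\gamma^{-1}\Gamma\gamma\backslash X$. Its class in a common finite covering of this manifold and the given one maps to a nonzero multiple of $[F]$, and so it is nonzero as well.
\end{proof}

\end{document}
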